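\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lm}{Lemma}[section]
\newtheorem{theor}{Theorem}[section]
\newtheorem{co}{Corollary}[section]

\def\Proof{{\sl Proof.}\ }
\def\s{\sigma}
\def\te{\theta}
\def\Z{\mathbb Z}
\def\RR{\mathbb R}
\def\ida{\mathfrak a}
\def\ch{\mathfrak c}
\def\Ap{\mathcal A}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\title{The automorphism group of the free metabelian group of rank four
is not finitely presented}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the automorphism group of the free metabelian group of rank $4$
is not finitely presented, which gives a negative answer to Problem (M2) of
\cite{BMS}. More generally, for every $n\geq 3$ the automorphism group of the
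free metabelian group of rank $n$ is not of type $FP_{n-2}$.
\end{abstract}

\section{Introduction}

Let $F_n$ be the free group with basis $x_1,\ldots,x_n$, and let
$M_n=F_n/F_n''$ be the free metabelian group of rank $n$. An automorphism of
$M_n$ is {\em tame} if it is induced by an automorphism of $F_n$. The
automorphisms acting trivially on $M_n/M_n'$ form the subgroup $\IA(M_n)$ of
$\Aut M_n$. A group $\Gamma$ is of {\em type $FP_k$} if the trivial
$\Z\Gamma$-module $\Z$ has a projective resolution which is finitely
generated in degrees $\leq k$. Type $FP_1$ means finite generation, and
finitely presented groups are of type $FP_2$.

\smallskip

In 1965 S.\,Bachmuth \cite{Bach} described $\IA(M_n)$ as a group of matrices
over a Laurent polynomial ring and showed that all automorphisms of $M_2$ are
tame. Bachmuth and Mochizuki \cite{BM82} proved that $\Aut M_3$ is not finitely
generated. For $n\geq 4$ all automorphisms of $M_n$ are tame by a theorem of
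Bachmuth and Mochizuki \cite{BM85} and of Roman'kov \cite{Rom}, so that
$\Aut M_n$ is finitely generated. The kernel of $\Aut F_n\to\Aut M_n$ is known
not to be finitely generated \cite{CF,Satoh}, but this does not say whether
finitely many elements generate it as a normal subgroup. More recently,
Ben-Ezra \cite{BE} studied the congruence subgroup problem for $\IA(M_n)$, and
Umirbaev \cite{U26} showed that the tameness theorem fails for free metabelian
Lie and associative algebras.

Problem (M2) in the list of Baumslag, Myasnikov and Shpilrain \cite{BMS} asks
whether the automorphism group of a free metabelian group of rank $>3$ is
finitely presented.

We prove that the answer is negative: $\Aut M_4$ is not finitely presented.
This is the case $n=4$ of the statement that $\Aut M_n$ is not of type
$FP_{n-2}$ for any $n\geq 3$; the case $n=3$ is the theorem of \cite{BM82}.
We also prove that a relatively free group of rank $4$ with nilpotent
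commutator subgroup has a finitely presented automorphism group if and only if
it is virtually nilpotent. For $n\geq 5$ our obstruction lies in degree
$n-2\geq 3$, and we make no claim about finite presentability in these ranks.

\smallskip

In outline, the proof resembles Umirbaev's proof that the Anick automorphism
is wild \cite{U07}. There, a system of defining relations is used to constrain
a block of size $n-1$ in the Jacobian matrices. The constraint is violated by
Cohn's matrix \cite{Cohn}
$$
\begin{pmatrix} 1+ab & b^2\\ -a^2 & 1-ab\end{pmatrix},
$$
because $a$ and $b$ are coprime but generate a proper ideal. We work
one dimension higher, and the presentation is the hypothesis to be
refuted. A finite system of relations constrains the action of the Jacobian
matrices on a space of dimension $n-1$. A coprime pair $a,b$ generating a
proper ideal then leads to $n-2$ commuting automorphisms which violate the
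constraint.

The constraint is expressed in a Euclidean building. For $n=3$ the building is
a tree, and the corresponding amalgams were already used in \cite{BM82}. The
closest results for linear groups are that $SL_3(\Z[t])$ is not finitely
presented \cite{KM} and that $SL_m(\Z[t])$ is not of type $FP_{m-1}$
\cite{BMW}. Our commuting matrices are a variant of those of Bux, Mohammadi and
Wortman \cite{BMW}. The new difficulty is that $\Aut M_n$ acts on the
coefficients of the matrices through $GL_n(\Z)$. It does not preserve the
valuation, and so it does not act on the building. We deal with this by means
of the membranes of Keel and Tevelev \cite{KT} and of a numerical invariant of
bases which is preserved by all automorphisms.

Section 2 contains the notation, the main technical result (Theorem \ref{t1})
and its consequences. In Section 3 we define the defect of a basis and show
that the apartments of bounded defect do not cover the building. In Section 4
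we construct commuting automorphisms which translate an apartment through any
given chamber, and we prove Theorem \ref{t1}.

\section{Main results}

Throughout the paper $n\geq 3$ and $m=n-1$. Put
$$
H=F_n/F_n',\qquad R=\Z H=\Z[x_1^{\pm1},\ldots,x_n^{\pm1}],\qquad \s_i=x_i-1,
$$
and let $\s$ be the row $(\s_1,\ldots,\s_n)$. Let $e_1,\ldots,e_n$ be the
standard basis of the module of columns $R^n$. The column $\partial(f)\in R^n$
of Fox derivatives of $f\in M_n$ is determined by the rules
$$
\partial(x_i)=e_i,\qquad \partial(fg)=\partial(f)+f\,\partial(g).
$$
By the Magnus embedding theorem, $\partial$ identifies the $R$-module $M_n'$
with
$$
W=\{w\in R^n : \s w=0\}.
$$
The Jacobian matrix $J(\varphi)$ of $\varphi\in\IA(M_n)$ has the columns
$\partial(\varphi(x_i))$. By \cite{Bach}, $J$ is an isomorphism
\begin{equation}\label{f1}
\IA(M_n)\ \cong\ \{P\in GL_n(R) : \s P=\s\},
\end{equation}
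and $\varphi$ acts on $W$ as multiplication by $J(\varphi)$. For an ideal
$\ida$ of $R$ let $\IA(M_n,\ida)$ be the group of all $\varphi\in\IA(M_n)$
with $J(\varphi)\equiv 1 \pmod{\ida}$.

Let $p$ be either $0$ or a prime, and put $M_{n,p}=M_n/(M_n')^p$. Thus
$M_{n,0}=M_n$, and for $p>0$ the group $M_{n,p}$ is free in the variety
$\mathfrak A_p\mathfrak A$ of extensions of elementary abelian $p$-groups by
abelian groups. There is a natural homomorphism $\Aut M_n\to\Out M_{n,p}$.

All results of the paper will be deduced from the next statement.

\begin{theor}\label{t1}
Let $\rho:\Gamma\to\Out M_{n,p}$ be a homomorphism of groups, and let $\ida$
be an ideal of $R$ not contained in $pR$. Suppose that $\Gamma$ is of type
$FP_{n-2}$. Then $\IA(M_n,\ida)$ has a subgroup $A\cong\Z^{n-2}$ which maps
isomorphically onto a subgroup $\bar A$ of $\Out M_{n,p}$, and such that

{\rm (a)} no subgroup of $\Gamma$ is mapped by $\rho$ isomorphically onto
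$\bar A$.

\noindent
If $n=4$ and $\Gamma$ is finitely presented, then $A$ can be chosen so that,
in addition,

{\rm (b)} the homomorphism $\rho:\rho^{-1}(\bar A)\to\bar A$ factors through a
free group.
\end{theor}

The proof occupies Sections 3 and 4. We first derive the consequences.

\begin{co}\label{c1}
Let $\Gamma$ be a subgroup of $\Aut M_n$ containing $\IA(M_n,\ida)$ for some
ideal $\ida\neq 0$. Then neither $\Gamma$ nor its image in $\Out M_n$ is of
type $FP_{n-2}$. In particular, $\Aut M_n$, $\Out M_n$ and $\IA(M_n)$ are not
of type $FP_{n-2}$.
\end{co}
\Proof
Take $p=0$ and let $\rho$ be the natural map to $\Out M_n$. For any
$A\subseteq\IA(M_n,\ida)$ the group $\Gamma$ contains $A$ and its image
contains $\bar A$. So (a) cannot hold for either group. $\Box$

\begin{co}\label{c2}
The group $\Aut M_4$ is not finitely presented. The kernel of
$\Aut F_4\to\Aut M_4$ is not the normal closure of a finite set.
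\end{co}
\Proof
By Corollary \ref{c1}, $\Aut M_4$ is not of type $FP_2$. The second statement
follows, since $\Aut F_4$ is finitely presented and maps onto $\Aut M_4$
\cite{BM85,Rom}. $\Box$

\smallskip

The next corollary is in the spirit of the theorem of Bieri and Strebel
\cite{BS} on free subgroups in finitely presented covers of metabelian groups.

\begin{co}\label{c3}
Let $\tau$ be a homomorphism of a finitely presented group $\Gamma$ onto
$\Aut M_4$. Then $\ker\tau$ maps onto a free group of infinite rank.
\end{co}
\Proof
Apply (b) to the composite $\Gamma\to\Out M_4$. The map $\tau^{-1}(A)\to A$ is
then a composite of two surjections $\tau^{-1}(A)\to F\to A$, where $F$ is
free. Hence $\ker\tau$ maps onto the kernel of $F\to A\cong\Z^2$. This kernel
is a nontrivial normal subgroup of infinite index in a free group, so it has
infinite rank. $\Box$

\begin{co}\label{c4}
Let $G$ be a relatively free group of rank $n\geq 3$ with nilpotent commutator
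subgroup.

{\rm (i)} If $n=3$, then $\Aut G$ is finitely generated if and only if $G$ is
virtually nilpotent.

{\rm (ii)} If $n=4$, then $\Aut G$ is finitely presented if and only if $G$ is
virtually nilpotent.

{\rm (iii)} If $G$ is metabelian, then $\Aut G$ is of type $FP_{n-2}$ if and
only if $G$ is virtually nilpotent.
\end{co}
\Proof
If $G$ is virtually nilpotent, then $\Out G$ is an arithmetic group \cite{BG}
and the group of inner automorphisms is virtually polycyclic. Therefore
$\Aut G$ is finitely presented and of type $FP_k$ for all $k$.

Suppose that $G$ is not virtually nilpotent. By a theorem of Groves
\cite{Groves}, in a solvable variety containing none of the varieties
$\mathfrak A_p\mathfrak A$ all finitely generated groups are virtually
nilpotent. Hence, for some prime $p$, the group $M_{n,p}$ is the quotient of
$G$ by a verbal subgroup. This gives $\rho:\Aut G\to\Out M_{n,p}$. Assume that
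$\Aut G$ has the finiteness property in question, and take $A$ from Theorem
\ref{t1}. Since $G/G''$ is the quotient of $M_n$ by a verbal subgroup, $A$
induces a subgroup $A_1$ of $\Aut(G/G'')$, and $A_1$ maps isomorphically onto
$\bar A$. In case (iii) this contradicts (a).

An endomorphism of $G$ which is the identity modulo $G''$ induces the identity
on $G/G'$ and on all factors of the lower central series of $G'$. Since $G'$
is nilpotent, these endomorphisms are automorphisms and form a solvable group.
Any automorphism of $G/G''$ and its inverse lift to endomorphisms of $G$. It
follows that $\Aut G\to\Aut(G/G'')$ is onto and has solvable kernel. So the
preimage of $A_1$ is a solvable group which $\rho$ maps onto $\bar A$. If
$n=3$, then $\bar A$ is infinite cyclic, and a lift of its generator
contradicts (a). If $n=4$, we contradict (b), because solvable subgroups of
free groups are cyclic. $\Box$

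\smallskip

For example, (ii) applies to the free centre-by-metabelian group of rank $4$,
whose automorphism group is finitely generated \cite{Stohr}. When $G/G''=M_3$,
statement (i) already follows from \cite{BM82} by the lifting argument above.

\section{Apartments of bounded defect}

Fix $p$. Put $\bar R=R/pR$ and $\bar W=W/pW$, so that $\bar W=M_{n,p}'$. The
augmentation ideal $\s R^n$ is a direct summand of the additive group of $R$.
Hence $\bar W$ is the kernel of $\s:\bar R^n\to\bar R$. Let $K$ be the field of
fractions of $\bar R$, let $k$ be its prime field, and put
$$
V=K\otimes_{\bar R}\bar W=\{w\in K^n : \s w=0\}.
$$
The vectors $u_i=\s_ne_i-\s_ie_n\in\bar W$, $1\leq i\leq m$, form a basis of
$V$, and
\begin{equation}\label{f2}
\s_n w=w_1u_1+\cdots+w_mu_m \qquad\mbox{for } w=\sum_{i=1}^n w_ie_i\in V.
\end{equation}

An automorphism $\gamma$ of $M_{n,p}$ acts on $H$, and hence on $\bar R$ and
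$K$. It acts on $\bar W$ and $V$ semilinearly:
$\gamma(rw)=\gamma(r)\gamma(w)$. Inner automorphisms act on $V$ as
multiplications by elements of $H$. Consequently, $\Out M_{n,p}$ permutes the
lines of $V$. It also permutes the {\em frames}, that is, the sets of $m$ lines
spanning $V$. The group $\IA(M_n)$ acts on $V$ linearly.

Put $t=x_n$. Let $v$ be the $t$-adic valuation of $K=k(x_1,\ldots,x_m)(t)$,
let $O$ be its valuation ring, and let $\hat K$ be the completion. The residue
field is $k(x_1,\ldots,x_m)$. The residues of the elements of $\bar R\cap O$
lie in the factorial ring
$$
D=k[x_1^{\pm1},\ldots,x_m^{\pm1}].
$$

Let $X$ be the Euclidean building of $V$ with respect to $v$. We use the
following standard facts (see \cite{AB,BT}). The space $X$ is a simplicial
complex of dimension $m-1$ and a complete CAT(0) space, and it does not change
if $V$ is replaced by $\hat V=\hat K\otimes_KV$. Its vertices are the homothety
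classes of $O$-lattices in $V$. Lattices with
$t\Lambda\subsetneq\Lambda'\subsetneq\Lambda$ give an edge. The simplices of
dimension $m-1$ are called chambers, and every simplex is a face of a chamber.
The points of $X$ are the additive norms $\nu$ on $\hat V$, taken up to adding
a constant. A basis $f=(f_1,\ldots,f_m)$ of $\hat V$ {\em splits} $\nu$ if
$$
\nu\Big(\sum c_if_i\Big)=\min_i\,\big(v(c_i)+\nu(f_i)\big)
\qquad\mbox{for all } c_i\in\hat K.
$$
The norms split by $f$ form the {\em apartment} $\Ap(f)$, which depends only
on the frame of $f$. It is a closed convex subcomplex, identified with the
Euclidean space $\RR^m/\RR(1,\ldots,1)$ by the coordinates $\nu(f_i)$. Its
vertices are the classes of the lattices with bases
$t^{l_1}f_1,\ldots,t^{l_m}f_m$, $l_i\in\Z$. Every chamber lies in $\Ap(f)$ for
some basis $f$ of $V$. The group $GL(V)$ acts on $X$ by simplicial isometries,
and scalars act trivially.

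In particular, $\IA(M_n)$ acts on $X$. Arbitrary automorphisms need not act on
$X$, but they do act on finite sets of lines. For a finite set $\Sigma$ of
lines spanning $V$, the {\em membrane} $[\Sigma]$ is the union of the
apartments of all frames contained in $\Sigma$. Membranes were studied in
\cite{KT,JSY}, where they are identified with tropical linear spaces. We
include a proof of the one property that we need.

\begin{lm}\label{l1}
Every membrane is contractible.
\end{lm}
\Proof
Let $y_1,\ldots,y_r$ span the lines of $\Sigma$, and let
$a=(a_1,\ldots,a_r)\in\RR^r$. Among the bases $y_{i_1},\ldots,y_{i_m}$ of $V$
choose one for which
$$
v(\det(y_{i_1},\ldots,y_{i_m}))-a_{i_1}-\cdots-a_{i_m}
$$
is minimal. Let $\nu_a$ be the norm split by this basis with
$\nu_a(y_{i_l})=a_{i_l}$ for all $l$. If $y_j=\sum_l c_ly_{i_l}$, then Cramer's
rule and minimality give $v(c_l)\geq a_j-a_{i_l}$. Hence $\nu_a(y_j)\geq a_j$
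for all $j$. By the ultrametric inequality, $\nu_a$ is the least norm with this
property. So it does not depend on the chosen basis.

The map $a\mapsto\nu_a$ induces a map $\RR^r/\RR(1,\ldots,1)\to[\Sigma]$. It is
continuous, being affine on each of finitely many closed polyhedra. The map
$\nu\mapsto(\nu(y_1),\ldots,\nu(y_r))$ in the opposite direction is also
continuous. If $\nu\in[\Sigma]$ and $a_j=\nu(y_j)$, then $\nu\geq\nu_a$ because
$\nu_a$ is least, and $\nu_a\geq\nu$ because $\nu$ is split by some of the
$y_j$. Thus $[\Sigma]$ is a retract of a Euclidean space. $\Box$

\smallskip

For $0\neq q\in kH$ let $\ord(q)$ be the order of vanishing of $q$ at the point
$(1,\ldots,1)$, that is, the largest $s$ such that $q$ lies in the $s$th power
of the augmentation ideal. For a homomorphism $\chi:H\to\Z$ let $q_\chi$ be the
sum of those terms of $q$ on which $\chi$ is minimal. Put
$$
\mu(q)=\max_\chi\,\ord(q_\chi).
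$$
This number is finite, since $q$ has only finitely many subsums. It does not
change if $q$ is multiplied by an element of $H$ or transformed by an
automorphism of $H$.

Let $f$ be a basis of $V$ contained in $\bar W$. Since $\bar W$ is finitely
generated, there is $0\neq q\in\bar R$ such that
\begin{equation}\label{f3}
q\bar W\subseteq \bar Rf_1+\cdots+\bar Rf_m.
\end{equation}
The least value of $\mu(q)$ over all such $q$ will be called the {\em defect}
of $f$. If $\gamma\in\Aut M_{n,p}$, then (\ref{f3}) holds for $q$ and $f$
exactly when it holds for $\gamma(q)$ and $\gamma(f)$. Hence {\em all
automorphisms of $M_{n,p}$ preserve the defect}.

Denote by $Y_N$ the union of the apartments of all bases of defect at most
$N$. It is an $\IA(M_n)$-invariant subcomplex of $X$.

\begin{lm}\label{l2}
For every finite set $\Sigma$ of lines spanning $V$ there is $N$ such that
$[\gamma\Sigma]\subseteq Y_N$ for all $\gamma\in\Out M_{n,p}$.
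\end{lm}
\Proof
Choose a nonzero vector of $\bar W$ on each line of $\Sigma$. Let $N$ be the
largest defect of a basis formed by these vectors. Every frame contained in
$\gamma\Sigma$ is spanned by the image of such a basis under an automorphism
representing $\gamma$. $\Box$

\smallskip

The next lemma plays the role of Cohn's theorem. The coprime pair is
$a=\s_1^{N+1}$, $b=\s_2^{N+1}$.

\begin{lm}\label{l3}
For every $N$ there is a chamber of $X$ which is not contained in $Y_N$.
\end{lm}
\Proof
Put
$$
\Lambda=Ou_1\oplus\cdots\oplus Ou_m,\qquad z=au_1+bu_2,\qquad
\Lambda'=Oz+t\Lambda.
$$
Since $m\geq 2$, we have $a,b\in D$, and $\Lambda,\Lambda'$ define an edge of
$X$. It suffices to show that this edge is not in $Y_N$.

Suppose that it lies in $\Ap(f)$, where the basis $f\subset\bar W$ satisfies
(\ref{f3}) with $\mu(q)\leq N$. Multiplication of $q$ and of the $f_i$ by
powers of $t$ preserves these conditions. So, after renumbering, we may assume
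that
$$
v(q)=0,\qquad \Lambda=Of_1\oplus\cdots\oplus Of_m,\qquad
\Lambda'=Of_1+t\Lambda.
$$
Then $f_1\equiv\lambda z\pmod{t\Lambda}$ for some
$0\neq\lambda\in k(x_1,\ldots,x_m)$.

The element $\s_n=t-1$ is a unit of $O$ with residue $-1$. By (\ref{f2}), the
residues of the coordinates of $f_1$ in the basis $u_1,\ldots,u_m$ lie in $D$.
Thus $\lambda a,\lambda b\in D$. As $a$ and $b$ are coprime, $\lambda\in D$.

By (\ref{f3}), we have $qu_j=\sum_i r_{ji}f_i$ with $r_{ji}\in\bar R$. Moreover,
$r_{ji}\in O$ because $qu_j\in\Lambda$. Denote the residues of $q$, $r_{11}$,
$r_{21}$ by $q_0,r_1,r_2\in D$. Comparing the coefficients of $f_1$ in
$qf_1\equiv\lambda qz\pmod{t\Lambda}$, we obtain
$$
q_0=\lambda(ar_1+br_2).
$$
Therefore $\ord(q_0)\geq N+1$. But $q_0=q_\chi$, where $\chi$ is the exponent
of $t$, and so $\ord(q_0)\leq\mu(q)\leq N$. This is a contradiction. $\Box$

\section{Jacobian matrices of commuting automorphisms}

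We keep the notation of Section 3 and fix an ideal $\ida\not\subseteq pR$. The
valuation of an element of $R$ means the valuation of its image in $K$.

\begin{lm}\label{l4}
For every chamber $\ch$ of $X$ there are an apartment $\Ap$ containing $\ch$
and a subgroup $A\cong\Z^{m-1}$ of $\IA(M_n,\ida)$ which preserves $\Ap$ and
acts on it faithfully as a cocompact lattice of translations.
\end{lm}
\Proof
Choose a basis $f\subset\bar W$ of $V$ with $\ch\subseteq\Ap(f)$. The vertices
of $\ch$ are the classes of $m$ lattices of the form
$\bigoplus_i Ot^{l_i}f_i$. Let $l$ be the largest of the differences
$|l_i-l_j|$ occurring in these lattices.

Lift $f_1,\ldots,f_m$ to $W$, and let $\Phi$ be the $n\times m$ matrix over $R$
with these columns. Then $\s\Phi=0$, and some minor $q$ of $\Phi$ of order $m$
is not in $pR$. The adjugate of the corresponding submatrix, completed by a
zero column, is an $m\times n$ matrix whose product with $\Phi$ is $q\cdot 1$.
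Multiply it by an element of $\ida\setminus pR$ and by a large power of
$t^{-1}$. We get an $m\times n$ matrix $\Psi$ with entries in $\ida$ such that
$$
\Psi\Phi=\te\cdot 1,\qquad \te\in R,\qquad v(\te)=-h,\qquad h>l.
$$

For a matrix $U=1+\te B\in GL_m(R)$, where $B$ has entries in $R$, put
$$
U^*=1+\Phi B\Psi .
$$
The matrices $U$ of this form constitute a group, and $U\mapsto U^*$ is a
homomorphism, since
$$
(1+\Phi B\Psi)(1+\Phi B'\Psi)=1+\Phi(B+B'+\te BB')\Psi .
$$
We have $\s U^*=\s$ and $U^*\Phi=\Phi U$. By (\ref{f1}), $U^*$ is the Jacobian
matrix of an element of $\IA(M_n,\ida)$. This element acts on $V$, in the basis
$f$, by the matrix $U$.

Let $\Pi$ be the permutation matrix of a cycle of length $m$, and put
$$
C=\diag(\te,\te^2,\ldots,\te^m)+\Pi .
$$
The characteristic polynomial of $C$ is
\begin{equation}\label{f4}
(\lambda-\te)(\lambda-\te^2)\cdots(\lambda-\te^m)-1.
\end{equation}
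By the Cayley--Hamilton theorem, the commuting matrices $C-\te^i$ are
invertible over $R$. They are congruent to $\Pi$ modulo $\te$. Hence the
matrices
$$
U_i=(C-\te^i)^m,\qquad 1\leq i\leq m-1,
$$
are congruent to $1$ modulo $\te$. Let $A$ be the abelian subgroup of
$\IA(M_n,\ida)$ generated by the automorphisms with Jacobian matrices
$U_1^*,\ldots,U_{m-1}^*$.

We now diagonalize $C$ over $\hat K$. For $i\neq j$ put
$$
h_{ij}=-v(\te^j-\te^i)=h\max(i,j).
$$
Fix $j$. The element $\te^j+\varepsilon$ is a root of (\ref{f4}) if and only if
$$
\varepsilon\prod_{i\neq j}\Big(1+\frac{\varepsilon}{\te^j-\te^i}\Big)
=\prod_{i\neq j}\frac{1}{\te^j-\te^i}.
$$
This equation has coefficients in $O$ and reduces to $\varepsilon=0$ modulo
$t$. By Hensel's lemma it has a solution in $\hat K$ of positive valuation. The
corresponding eigenvalue $\lambda_j$ of $C$ satisfies
\begin{equation}\label{f5}
v(\lambda_j-\te^i)=-h_{ij}\quad (i\neq j),\qquad
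v(\lambda_j-\te^j)=\sum_{i\neq j}h_{ij}.
\end{equation}
Let $(s_1,\ldots,s_m)$ be an eigenvector for $\lambda_j$, scaled so that
$\min v(s_i)=0$. For each $i$ the product $(\lambda_j-\te^i)s_i$ is another
coordinate of this vector. Hence $v(s_i)\geq h$ for $i\neq j$, and we may take
$s_j=1$.

Thus the eigenvectors are the columns of a matrix $S\equiv 1\pmod{t^h}$. Let
$\Ap=S\Ap(f)$ be the apartment of this eigenbasis. Since $h>l$, the matrix $S$
fixes all vertices of $\ch$. Therefore $\ch\subseteq\Ap$.

The matrix $U_i$ acts on $\Ap=\RR^m/\RR(1,\ldots,1)$ as the translation by the
vector with coordinates $-m\,v(\lambda_j-\te^i)$, $1\leq j\leq m$. By
(\ref{f5}), the symmetric matrix $L=(v(\lambda_j-\te^i))_{1\leq i,j\leq m}$ is
the matrix of the quadratic form $\sum_{i<j}h_{ij}(\xi_i-\xi_j)^2$. Its kernel
is spanned by $(1,\ldots,1)$. So the first $m-1$ rows of $L$ form a basis of
the hyperplane $\sum\xi_j=0$, and they project to a basis of
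$\RR^m/\RR(1,\ldots,1)$. This proves the lemma. $\Box$

\begin{theor}\label{t2}
For every $N$ there are a subgroup $A\cong\Z^{m-1}$ of $\IA(M_n,\ida)$, an
apartment $\Ap$ on which $A$ acts faithfully as a cocompact lattice of
translations, a point $c\in\Ap$, and a continuous $A$-equivariant map
$\pi:X\to\Ap$ such that
$$
\pi(Y_N)\subseteq\Ap\setminus Ac .
$$
The group $A$ maps injectively to $\Out M_{n,p}$.
\end{theor}
\Proof
Take a chamber $\ch$ from Lemma \ref{l3}, and then $A$ and $\Ap$ from Lemma
\ref{l4}. Inner automorphisms of $M_{n,p}$ act trivially on $X$, which gives
the last statement.

Let $c$ be an interior point of $\ch$. Since $Y_N$ is an $A$-invariant
subcomplex not containing $\ch$, it does not meet $Ac$. Let $\pi$ be the
nearest point projection onto the closed convex set $\Ap$. It is continuous and
$A$-equivariant. If $x\neq c$, then the geodesic from $c$ to $x$ starts inside
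$\ch\subseteq\Ap$, so $c$ is not the point of $\Ap$ nearest to $x$. Hence
$\pi^{-1}(Ac)=Ac$. $\Box$

\bigskip

{\bf Proof of Theorem \ref{t1}.}
Fix a frame $\Sigma_0$. To a finite nonempty family $s$ of elements of $\Gamma$
we attach the membrane
$$
X(s)=\Big[\,\bigcup_{g\in s}\rho(g)\Sigma_0\Big].
$$
It is contractible by Lemma \ref{l1}, and $X(s')\subseteq X(s)$ if $s'$ is a
subfamily of $s$. If $\rho(\gamma)$ is induced by $\varphi\in\IA(M_n)$, then
$X(\gamma s)=\varphi X(s)$. By Lemma \ref{l2}, for every finite collection
$\mathcal S$ of families there is $N$ such that
\begin{equation}\label{f6}
X(\gamma s)\subseteq Y_N\qquad
\mbox{for all }\gamma\in\Gamma,\ s\in\mathcal S.
\end{equation}

Let $E_*$ be the standard free resolution of $\Z$ over $\Z\Gamma$. Thus $E_j$
is the free abelian group on the tuples $(g_0,\ldots,g_j)\in\Gamma^{j+1}$. Let
$P_*$ be a projective resolution which is finitely generated in degrees
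$\leq m-1=n-2$. Let $\psi:E_*\to P_*\to E_*$ be a composite of
$\Gamma$-equivariant chain maps preserving the augmentation. There is a finite
set $\mathcal S$ of tuples such that, for $j\leq m-1$, the group $\psi(E_j)$
lies in the span of the $\Gamma$-translates of the members of $\mathcal S$.

If $n=4$ and $\Gamma$ is finitely presented, let $\mathcal K$ be the Cayley
$2$-complex of a finite presentation. It is simply connected, and $\Gamma$
permutes its cells freely with finitely many orbits. In this case we add to
$\mathcal S$ the vertex set of one cell from each orbit.

Choose $N$ satisfying (\ref{f6}), and take $A$, $\Ap$, $c$ and $\pi$ from
Theorem \ref{t2}. Let $\bar A\cong A$ be the image of $A$ in $\Out M_{n,p}$.
The group $\Delta=\rho^{-1}(\bar A)$ acts on $X$ through $A$. The quotient
$T=\Ap/A$ is a torus of dimension $m-1$, and $T_0=(\Ap\setminus Ac)/A$ is this
torus with one point removed.

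\smallskip

(a) Suppose that $\rho$ maps a subgroup of $\Gamma$ isomorphically onto
$\bar A$, and identify this subgroup with $A$. Then $E_*$ is a free resolution
of $\Z$ over $\Z A$. Denote singular chains by $C_*$. The membranes are
acyclic, and $A$ permutes the tuples freely. So, by induction on the degree,
there is an $A$-equivariant chain map $\kappa:E_*\to C_*(X)$ which preserves
the augmentation and satisfies $\kappa(s)\in C_*(X(s))$ for every tuple $s$.

The composite
$$
\pi_*\kappa\psi:E_*\longrightarrow C_*(\Ap)
$$
is an augmentation preserving map between free resolutions of $\Z$ over $\Z A$.
On coinvariants it therefore induces an isomorphism
$H_{m-1}(A)\to H_{m-1}(T)\cong\Z$. On the other hand, by (\ref{f6}) and Theorem
\ref{t2}, in degrees $\leq m-1$ this composite takes values in
$C_*(\Ap\setminus Ac)$. Hence the fundamental class of $T$ is represented by a
cycle in $T_0$. This is impossible, since $H_{m-1}(T_0)=0$.

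\smallskip

(b) Here $m=3$. The membranes are connected and simply connected, and $\Delta$
permutes the cells of $\mathcal K$ freely. So, skeleton by skeleton, we obtain
a continuous $\Delta$-equivariant map $\kappa:\mathcal K\to X$ which sends a
closed cell with vertex set $s$ into $X(s)$. By (\ref{f6}), its image lies in
$Y_N$. Therefore $\pi\kappa$ induces a map $\mathcal K/\Delta\to T_0$, and we
get homomorphisms
$$
\Delta=\pi_1(\mathcal K/\Delta)\longrightarrow\pi_1(T_0)
\longrightarrow\pi_1(T)=\bar A .
$$
Their composite is $\rho$, because $\pi\kappa:\mathcal K\to\Ap$ is an
equivariant map of the universal covers. The fundamental group of the punctured
$2$-torus $T_0$ is free. $\Box$

\end{document}
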